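\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Kolmogorov-Zakharov spectra]{On the stationary problem for the forced wave kinetic equation and its Kolmogorov-Zakharov spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The wave kinetic equation of the cubic Schr\"odinger equation in three dimensions is the cubic part of the Boltzmann-Nordheim equation. Zakharov's theory predicts that forcing drives it to a stationary state with two cascades. We construct radial stationary states for every source with finite input of mass and energy. We then show that every such state without condensate is comparable to $x^{-7/6}$ at low energies $x$, and is asymptotic to an explicit multiple of $x^{-3/2}(\log x)^{-1/3}$ at high energies. These laws hold after integration over energy shells. For non-increasing sources we construct states for which they hold pointwise. No smallness is assumed.
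\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the turbulent stationary states of a gas of weakly interacting waves in $\R^3$. At large occupation numbers only the cubic terms of the Boltzmann-Nordheim operator for bosons matter. They form the wave kinetic operator of the cubic Schr\"odinger equation \cite{DH}. For a radial distribution, written as a function $f$ of the energy $x=|k|^2$, this operator is a constant multiple of
\begin{equation}\label{Q}
Q(f)(x)=\iint W\,\big[f_3f_4(f+f_2)-ff_2(f_3+f_4)\big]\,dx_3\,dx_4 .
\end{equation}
Here $x_2=x_3+x_4-x$, $f_i=f(x_i)$, the integral runs over $x_2,x_3,x_4>0$, and
$$W=x^{-1/2}\min\{\sqrt x,\sqrt{x_2},\sqrt{x_3},\sqrt{x_4}\}.$$
The distribution of mass is the measure $g=\sqrt x\,f\,dx$.

\subsection{The problem and its motivations}

Given a source $S\geq0$, we look for $f\geq 0$ such that
\begin{equation}\label{stat}
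Q(f)+S=0\quad\text{in }(0,\infty).
\end{equation}
The source $\sigma=\sqrt x\,S\,dx$ injects mass and energy at the rates
\begin{equation}\label{JPi}
J=\int d\sigma,\qquad \Pi=\int x\,d\sigma .
\end{equation}
Collisions conserve both quantities, so they must leave through the ends of $(0,\infty)$. The central prediction of wave turbulence \cite{ZLF,DNPZ,ZSKN} is that the mass goes to $0$, the energy goes to $\infty$, and
\begin{equation}\label{KZ}
f\approx J^{1/3}x^{-7/6}\quad (x\to0),\qquad f\approx\Pi^{1/3}x^{-3/2}(\log x)^{-1/3}\quad (x\to\infty),
\end{equation}
whatever the shape of the source. These are the Kolmogorov-Zakharov spectra of the inverse and of the direct cascade. The problem is to show that such states exist, and that stationarity forces \eqref{KZ}.

\subsection{\textit{A priori} expectations for the two cascades}

We first record the weak form of $Q$. For $0<y\leq z\leq s$ put $h=z-y$ and $\xi=(y+z-s)_+$, and define
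\begin{equation}\label{Kpsi}
3K_\psi(y,z,s)=\frac{\psi(s+h)+\psi(s-h)-2\psi(s)}{\sqrt{zs}}
+\sqrt{\frac{\xi}{y}}\;\frac{\psi(s)+\psi(\xi)-\psi(y)-\psi(z)}{\sqrt{zs}} .
\end{equation}
We drop the second term if $y=0$, set $K_\psi=0$ if $z=0$, and extend $K_\psi$ symmetrically to $[0,\infty)^3$. Throughout the paper, $y\leq z\leq s$ denotes the increasing rearrangement of a triple.

\begin{lemma}\label{lem:weak}
If $f$ is bounded with bounded support and $\psi$ is continuous, then
$$\int\psi\,Q(f)\sqrt x\,dx=\int K_\psi\,dg^{\otimes3}.$$
\end{lemma}

This is classical. After relabelling, the left side is the integral of
$$\min_i\sqrt{x_i}\,f_1f_2f_3\,(\psi_3+\psi_4-\psi_1-\psi_2),\qquad x_4=x_1+x_2-x_3>0,$$
and one averages over the three choices of $x_3$ in a triple. For $\psi=(r-x)_+$ the kernel is $K_r$, where
\begin{equation}\label{Kr}
3K_r=\frac{(z-y-|s-r|)_+}{\sqrt{zs}}+\sqrt{\frac\xi y}\;\frac{(\min\{r-\xi,\,s-r,\,s-z\})_+}{\sqrt{zs}}\geq0 .
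\end{equation}
Testing \eqref{stat} formally against $\min(r,x)=r-(r-x)_+$ gives the \emph{flux identity}
\begin{equation}\label{flux}
P[g](r):=\int K_r\,dg^{\otimes 3}=\int\min(r,x)\,d\sigma(x)=:p(r).
\end{equation}

The next few lines are heuristic. Let $M(r)$ be the mass below $r$, and $\mu(r)$ the mass at energies comparable to $r$. One expects $P\approx M\mu^2$. For small $r$ we have $p\approx Jr$, which suggests $\mu\approx M\approx(Jr)^{1/3}$. For large $r$ we have $p\approx\Pi$ and $\mu\approx dM/d\log r$, which suggests $\mu\approx\Pi^{1/3}(\log r)^{-1/3}$. This is \eqref{KZ}. The argument overlooks that $P$ vanishes on Dirac masses, so the size of the flux does not bound the mass.

\subsection{Previous studies}

The power laws are due to Zakharov and his collaborators \cite{ZLF,DNPZ}. The pure power $x^{-3/2}$ does not carry a finite constant flux. Its logarithmic correction is derived formally, and tested numerically, in \cite{ZSKN}.

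Most rigorous work concerns the unforced evolution. Escobedo, Mischler and Vel\'azquez \cite{EMV} constructed local in time solutions of the Boltzmann-Nordheim equation with an $x^{-7/6}$ singularity. The sign of $K_\psi$ for convex $\psi$ underlies the condensation results of Escobedo and Vel\'azquez \cite{EV1,EV2} and of Lu \cite{Lu}; see \cite{LL} for recent progress on condensation. Kierkels and Vel\'azquez \cite{KV} studied the quadratic equation for waves coupled to a large condensate, whose stationary version appears in our Section \ref{sec:direct}.

The closest work is that of Collot, Dietert and Germain \cite{CDG}. They conjecture that the two cascades develop generically. They prove that the spectrum $x^{-7/6}$ is stable in the radial stationary setting, which gives forced stationary solutions as small perturbations of it. To our knowledge, there is no existence result for \eqref{stat} outside this perturbative regime, and no proof of the logarithmic law. For coagulation equations, stationary states with a source were studied through a flux identity in \cite{FLNV}.

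\subsection{Our goals and strategy}

We prove existence for all sources and determine the spectra of all the resulting states.

Parts of our argument resemble the way Briant and Einav \cite{BE}, following Arkeryd \cite{Ark}, handle the cubic bosonic operator. They compare gain and loss, control them by the supremum norm and by integrals over Carleman's hyperplanes, test against convex functions in the manner of Povzner, and construct solutions by an explicit Euler scheme for a truncated operator. We use a similar Euler step at a fixed point. For a radial function, the integral over a plane at distance $\sqrt y$ from the origin is $\pi\int_y^\infty f$. These integrals remain usable for the unbounded states \eqref{KZ}.

Three main ingredients are needed. The first is a bound on the mass: near a large concentration of mass, the gain of variance exceeds the loss, so a stationary state cannot concentrate. The second is a uniqueness theorem for the quadratic equation that governs high energies. The third is that an Euler step for $Q$ preserves non-increasing functions.

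\subsection{Organisation of the article}

Section \ref{sec:main} states the results. Section \ref{sec:apriori} contains the \textit{a priori} estimates and treats the inverse cascade. Section \ref{sec:direct} treats the direct cascade, and Section \ref{sec:exist} proves existence. Two computations are left to the Appendix.

\section{Main results}\label{sec:main}

A \emph{source} is a non-zero measure $\sigma\geq0$ on $(0,\infty)$ for which $J$ and $\Pi$ in \eqref{JPi} are finite. The function $p$ is then concave and non-decreasing, and
$$p(r)\leq\min(Jr,\Pi),\qquad \lim_{r\to0}p(r)/r=J,\qquad\lim_{r\to\infty}p(r)=\Pi .$$
For a measure $g\geq0$ on $[0,\infty)$ we write
$$M(r)=g([0,r]),\qquad\mu(r)=g((r/2,r]).$$
The letters $c,C$ denote positive absolute constants, unless a dependence is indicated.

\begin{definition}
A locally finite measure $g\geq0$ on $[0,\infty)$ is a \emph{stationary state} with source $\sigma$ if $P[g](r)=p(r)$ for all $r>0$. It is \emph{without condensate} if $g(\{0\})=0$.
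\end{definition}

Let $\chi$ have compact support in $(0,\infty)$, and let $\chi''$ be a finite measure. Then $K_\chi=\int K_r\,\chi''(dr)$, so every stationary state satisfies the weak form of \eqref{stat},
\begin{equation}\label{weak}
\int K_\chi\,dg^{\otimes3}+\int\chi\,d\sigma=0,
\end{equation}
with absolutely convergent integrals. Equation \eqref{weak} determines $P[g]$ up to an affine function of $r$. The definition fixes that function by requiring that no mass enter from infinity and no energy from the origin.

\begin{theorem}\label{theo:exist}
Every source admits a stationary state without condensate.
\end{theorem}

\begin{theorem}\label{theo:spectra}
Let $g$ be any stationary state without condensate.
\begin{itemize}
\item[(i)] There are absolute constants $c,C>0$ and $L_0>1$ such that, for all small enough $r$,
$$c\,(Jr)^{1/3}\leq g((r/L_0,r])\leq M(r)\leq C\,(Jr)^{1/3}.$$
\item[(ii)] For every $L>1$,
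$$\lim_{r\to\infty}(\log r)^{1/3}\,g((r,Lr])=C_*\Pi^{1/3}\log L,\qquad C_*=\big(6(\pi-4\log2)\big)^{-1/3}.$$
\end{itemize}
\end{theorem}

\begin{theorem}\label{theo:pointwise}
Let $\sigma=\sqrt x\,S\,dx$ be a source with $S$ non-increasing. Then there is a non-increasing $f>0$ that solves \eqref{stat} almost everywhere, with absolutely convergent collision integral, and such that $\sqrt x\,f\,dx$ is a stationary state. It satisfies
$$cJ^{1/3}\leq x^{7/6}f(x)\leq CJ^{1/3}\ \text{ for small }x,\qquad \lim_{x\to\infty}x^{3/2}(\log x)^{1/3}f(x)=C_*\Pi^{1/3}.$$
\end{theorem}

\begin{remark}
We comment on the scope of these statements.
\begin{enumerate}
\item Theorem \ref{theo:pointwise} covers Gaussian forcing and uniform forcing on a ball. For other sources we obtain the spectra only in the integrated form of Theorem \ref{theo:spectra}.
\item In the direct cascade we obtain the exact asymptotics. In the inverse cascade we obtain the exponent and the dependence on $J$, but we do not prove that $x^{7/6}f(x)$ has a limit.
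\item All states considered are radial. We do not address their uniqueness or their dynamical stability.
\end{enumerate}
\end{remark}

\section{A priori estimate: control of the mass by the flux}\label{sec:apriori}

The kernel $K_r(y,z,s)$ is homogeneous of degree $0$ in $(r,y,z,s)$. Hence $E\mapsto a\,g(bE)$ is a stationary state whenever $g$ is one, with $p(r)$ replaced by $a^3p(br)$.

\subsection{Key properties of the flux}

\begin{lemma}\label{lem:kernel}
The function $K_r$ is continuous on $[0,\infty)^3$, and $0\leq K_r\leq1$. Moreover,
\begin{align}
K_r&\leq\frac rs\min\big\{1,\sqrt{r/y}\big\}\one_{z\geq s/2}&&\text{if }s\geq4r,\label{far}\\
K_r&\leq(z-|s-r|)_+/\sqrt{zs}&&\text{if }z\leq r/2.\label{near}
\end{align}
Consequently, for every measure $g\geq0$ and every $N\geq4$,
\begin{equation}\label{tail}
\int_{s>Nr}K_r\,dg^{\otimes3}\leq\frac CN\Big(M(r)+\sum_{j\geq1}2^{-j/2}\mu(2^jr)\Big)\sum_{j\geq0}2^{-j}\mu(2^jNr)^2 .
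\end{equation}
\end{lemma}

\begin{proof}
The first term of \eqref{Kr} vanishes unless $s>r/2$, and it is at most $\sqrt{z/s}$. The second vanishes unless $r<s<2z$ and $s-z<y$, and it is at most $y/\sqrt{zs}$ because $\xi\leq y$. This gives the continuity, the bound by $1$, and \eqref{near}.

Let $s\geq4r$. Both terms vanish unless $z\geq s/2$. The numerator of the first is at most $r\one_{y<r}$. In the second, $\xi\leq\min(r,y)$ and the minimum is at most $r$. This gives \eqref{far}. Summing over dyadic ranges of $s$ and $y$ gives \eqref{tail}.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $g\geq0$ satisfy $P[g]\leq p$. Then, for $0<\ell\leq b/2$ and $r>0$,
\begin{align}
M(b-2\ell)\,g([b,b+\ell])^2&\leq 2b\,p(b)/\ell,\label{sep}\\
M(r/4)\,\mu(r)^2&\leq C\,p(r).\label{Mmu}
\end{align}
\end{lemma}

\begin{proof}
If $y\leq b-2\ell$ and $z,s\in[b,b+\ell]$, then $3K_b\geq\ell/(2b)$. The small entry can occupy three positions in the triple, and \eqref{sep} follows. For \eqref{Mmu}, take $\ell=b/4$ and cover $(r/2,r]$ by four intervals $[b,5b/4]$ with $r/2\leq b\leq r$.
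\end{proof}

\subsection{Absence of concentration}

\begin{prop}\label{prop:conc}
Let $g$ be a stationary state, possibly with a condensate, such that
\begin{equation}\label{charge}
g((0,\eps))>0\quad\text{for all }\eps>0 .
\end{equation}
Then $\mu(r)\leq C\,p(r)^{1/3}$ for all $r>0$.
\end{prop}

\begin{proof}
Let $\theta>0$ be a small absolute constant, fixed in Step 3, and let $\ell=\theta^2$. By scaling and covering, it suffices to bound $m=g([1,1+\ell])$ by a constant depending only on $\theta$, under the normalisation $p(1)=1$. Then $p(r)\leq\max(1,r)$. We assume that $m$ is large in terms of $\theta$ and derive a contradiction.

\smallskip
\textit{Step 1: the remaining mass is small.} Let $I=(1-2\ell,1+3\ell)$ and $m_0=g(I)\geq m$. By \eqref{sep},
$$M(1-2\ell)\leq\frac2{\ell m^2},\qquad g([b,b+\ell])^2\leq\frac{32}{\ell m}\quad\text{for }1+3\ell\leq b\leq4 .$$
Thus $g([0,4]\setminus I)\leq1$ when $m$ is large. Next let
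$$E=\iint\one_{\{s>4,\ 0\leq s-z<2\}}\frac{dg(z)\,dg(s)}{\sqrt{zs}} .$$
For such a pair $(z,s)$ and $y\in[1,1+\ell]$ we have $3K_4\geq1/(2\sqrt{zs})$. Hence $mE\leq2p(4)\leq 8$, and $E\leq1$ when $m$ is large.

\smallskip
\textit{Step 2: a test function.} Let $a$ be the barycentre of $g|_I$, and let
$$\chi(x)=\big(\min\{|x-a|,\,2\theta-|x-a|\}\big)_+^2,\qquad V=[a-2\theta,a+2\theta]\subset[1/2,2].$$
For all real $t$ and $h$,
\begin{equation}\label{chi}
\chi(t+h)+\chi(t-h)-2\chi(t)\geq-16\,\chi(t)\,|h|/\theta .
\end{equation}
This is clear if $|h|\geq\theta/2$. If $|h|<\theta/2$, convexity makes the left side non-negative unless $t$ is within $|h|$ of $a\pm\theta$. In that case $\chi(t)\geq\theta^2/4$, and \eqref{chi} holds because $\chi$ is $2\theta$-Lipschitz. Put
$$X_0=\int_I\chi\,dg,\qquad X_1=\int_{V\setminus I}\chi\,dg,\qquad X=X_0+X_1 .$$

\smallskip
\textit{Step 3: the gain exceeds the loss.} Call a triple \emph{principal} if it lies in $V^3$ and at least two of its entries lie in $I$. For such a triple all the energies in \eqref{Kpsi} are $1+O(\theta)$. Collecting the coefficients of $\chi(y),\chi(z),\chi(s)$, we find
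\begin{equation}\label{principal}
3K_\chi\geq(1-C\theta)\big[\chi(s+h)+\chi(s-h)+\chi(\xi)\big]-(1+C\theta)\big[\chi(y)+\chi(z)+\chi(s)\big].
\end{equation}
The three points in the first bracket are obtained by adding two entries and subtracting the third.

On $I+I-I$ we have $\chi=(x-a)^2$. Since variances add,
$$\int_{I^3}\chi(x_1+x_2-x_3)\,dg^{\otimes3}=3m_0^2X_0 .$$
So $I^3$ contributes at least $(2-C\theta)m_0^2X_0$ to $\int K_\chi\,dg^{\otimes3}$.

For $x_1,x_2\in I$ and $t\in V\setminus I$, keep only the terms $\chi(t\pm(x_1-x_2))$ in the first bracket of \eqref{principal}. Since $|x_1-x_2|\leq5\theta^2$, \eqref{chi} gives
$$3K_\chi\geq(1-C\theta)\chi(t)-2\chi(x_1)-2\chi(x_2).$$
These triples therefore contribute at least $(1-C\theta)m_0^2X_1-4m_0X_0$. We now fix $\theta$ so that the principal triples contribute at least $(\frac12m_0^2-4m_0)X$ in total.

For a non-principal triple with $s\leq4$, \eqref{Kpsi} and \eqref{chi} give
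$$3K_\chi\geq-\frac{16}\theta\big[\chi(y)+\chi(z)+\chi(s)\big].$$
If one entry of such a triple is in $V$, the other two are not both in $I$. By Step 1, these triples contribute at least $-16(2m_0+1)X/\theta$.

Finally let $s>4$. Then $\chi(s)=0$, and $\xi=0$ whenever $\chi(z)>0$. Hence
$$3K_\chi\geq-\chi(y)\one_{s-z<2}/\sqrt{zs},$$
and these triples contribute at least $-2EX\geq-2X$. Altogether, by \eqref{weak},
$$0\geq\int K_\chi\,dg^{\otimes3}\geq\Big(\frac{m_0^2}2-C_\theta(m_0+1)\Big)X .$$
For large $m$ this forces $X=0$.

\smallskip
\textit{Step 4: conclusion.} Now $\chi=0$ holds $g$-almost everywhere. Therefore $g(\{a\})=m_0$, and $K_\chi\geq0$ almost everywhere. But $K_\chi>0$ on the set $\{0<y<z<\theta,\ s=a\}$, which has positive measure by \eqref{charge}. This contradicts $\int K_\chi\,dg^{\otimes3}\leq0$.
\end{proof}

\begin{lemma}\label{lem:charge}
Every stationary state without condensate satisfies \eqref{charge}.
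\end{lemma}

\begin{proof}
Suppose that $g([0,\eps))=0$. Let $y\geq\eps$ and $r\leq\eps/4$. The first term of \eqref{Kr} vanishes, and the second vanishes unless $0<\xi<r$. In that case $s-z=y-\xi\geq3\eps/4$, so the minimum appearing in $K_{\eps/2}$ is at least $\eps/4$. Thus
$$K_r\leq(4r/\eps)\,\one_{0<\xi<r}\,K_{\eps/2}.$$
By dominated convergence $P[g](r)/r\to0$ as $r\to0$, whereas $p(r)/r\to J>0$.
\end{proof}

\subsection{The inverse cascade}

\begin{proof}[Proof of Theorem \ref{theo:spectra}(i)]
Proposition \ref{prop:conc} and Lemma \ref{lem:charge} give $\mu(r)\leq C(Jr)^{1/3}$ for all $r$. Summing over dyadic shells gives $M(r)\leq C(Jr)^{1/3}$. We insert these bounds in \eqref{tail} and use $K_r\leq1$ for $s\leq Nr$, which gives
$$p(r)\leq M(Nr)^3+CN^{-1/3}Jr .$$
For small $r$ we have $p(r)\geq Jr/2$. Fixing a large absolute $N$, we obtain $M(r)\geq c(Jr)^{1/3}$ for small $r$. It remains to subtract $M(r/L_0)\leq C(Jr/L_0)^{1/3}$, with $L_0$ large.
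\end{proof}

\section{The direct cascade}\label{sec:direct}

Seen from a very high energy, the mass at lower energies acts as a large condensate. This leads to the symmetric bilinear flux
$$\cP(\varphi,\tilde\varphi)(r)=\iint\big(\min(z,s)-|\max(z,s)-r|\big)_+\,\varphi(dz)\,\tilde\varphi(ds)$$
for measures on $(0,\infty)$. In this formula, and in all double integrals of this section, the pair $(z,s)$ is not ordered. Let $\varphi_0(x)=x^{-3/2}$, which we identify with the measure $\varphi_0\,dx$. A computation given in Appendix \ref{app:const} shows that
\begin{equation}\label{kappa}
\cP(\varphi_0,\varphi_0)\equiv\kappa:=4(\pi-4\log2).
\end{equation}
We shall work with measures satisfying, for some $c_0,C_0>0$ and $L_1>1$,
\begin{equation}\label{scale}
\varphi((r/2,r])\leq C_0r^{-1/2},\qquad\varphi([r/L_1,r])\geq c_0r^{-1/2}\qquad\text{for all }r>0 .
\end{equation}
For such measures, \eqref{far} and \eqref{near} at $y=0$ imply the following locality property. For $\zeta\in C_c(0,\infty)$ and $N$ large,
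\begin{equation}\label{local}
\text{the pairs outside }[1/N,N]^2\text{ contribute at most }C_{\zeta,C_0}/N\text{ to }\int|\zeta|\,\cP(\varphi,\varphi)\,dr .
\end{equation}

\subsection{Reduction to a quadratic equation}

\begin{lemma}\label{lem:blowdown}
Let $g$ be a stationary state without condensate, with $\Pi=1$. Then $M(r)\to\infty$ and $M(2r)/M(r)\to1$ as $r\to\infty$. Define measures on $(0,\infty)$ by
$$\gamma_R(E)=M(R)^{1/2}g(RE).$$
Every sequence $R\to\infty$ has a subsequence along which $\gamma_R$ converges vaguely to a measure $\sqrt x\,\varphi$, where $\varphi$ satisfies \eqref{scale} and $\cP(\varphi,\varphi)=1$ almost everywhere.
\end{lemma}

\begin{proof}
\textit{Step 1: upper bounds.} By Proposition \ref{prop:conc} and Lemma \ref{lem:charge}, $\mu\leq C$. For large $r$, \eqref{tail} gives
$$1/2\leq M(Nr)^3+C(M(r)+1)/N .$$
Fixing $N$ large, we find $r_1$ such that $M(r)\geq c$ for $r\geq r_1$. It follows, using \eqref{Mmu} for the second bound, that
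\begin{equation}\label{slow}
M(2^jr)\leq C(1+j)M(r),\qquad\mu(r)^2\leq C/M(r)\qquad(r\geq4r_1,\ j\geq0).
\end{equation}

\smallskip
\textit{Step 2: locality.} For $\zeta\in C_c(0,\infty)$ let $K^\zeta=\int K_r\,\zeta(r)\,dr$. By homogeneity,
\begin{equation}\label{avflux}
\int K^\zeta\Big(\frac yR,\frac zR,\frac sR\Big)\,dg^{\otimes3}=\int\zeta(r)\,p(Rr)\,dr\longrightarrow\int\zeta\qquad(R\to\infty).
\end{equation}
We claim that, for $N$ large, the triples with $s>NR$ or $z\leq R/N$ contribute at most $C_\zeta/N+o(1)$ in absolute value.

For $s>NR$ this follows from \eqref{tail} and \eqref{slow}. For $z\leq R/N$, \eqref{near} bounds the integrand by
$$C_\zeta(z/R)^{3/2}\one_{R/C_\zeta\leq s\leq C_\zeta R}.$$
The integration in $y$ gives a factor at most $M(R)$, and the one in $s$ a factor $C_\zeta M(R)^{-1/2}$. By \eqref{slow},
$$\int_{[0,R/N]}\Big(\frac zR\Big)^{3/2}dg\leq CM(R)^{-1/2}\sum_{j\geq0}\frac{(\log(2^jN))^{1/2}}{(2^jN)^{3/2}}+O(R^{-3/2}).$$
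Since $M(R)=O(\log R)$, the claim follows.

\smallskip
\textit{Step 3: lower bounds.} Fix one $\zeta\geq0$ with $\int\zeta=1$, and fix $N$ large. Since $K^\zeta\leq1$, Step 2 gives
\begin{equation}\label{window}
M(NR)\,g((R/N,NR])^2\geq c\qquad\text{for large }R .
\end{equation}
Hence $M$ is unbounded, and $M(2r)/M(r)\to1$ because $\mu\leq C$. By \eqref{slow} and \eqref{window}, the family $\gamma_R$ is vaguely precompact, and its limits $\sqrt x\,\varphi$ satisfy \eqref{scale}.

\smallskip
\textit{Step 4: the limit.} Let $\zeta$ be arbitrary, and choose $N$ such that $\varphi$ has no atom at $N$ or $1/N$. Consider the triples in \eqref{avflux} with $R/N<z\leq s\leq NR$, and let $0<\eps<1/N$. Those with $y>\eps R$ contribute at most $C_\zeta\,g((\eps R,NR])^3$, which tends to $0$ by \eqref{slow}. For the others, the total mass in $y$ is $M(\eps R)\sim M(R)$, and $K^\zeta$ is uniformly continuous on compact sets. Let $R\to\infty$ and then $\eps\to0$. The contribution of these triples tends to
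$$3\iint_{[1/N,N]^2}K^\zeta(0,z,s)\sqrt{zs}\;\varphi(dz)\,\varphi(ds).$$
Now let $N\to\infty$. By \eqref{Kr}, \eqref{local} and Step 2, we obtain $\int\zeta\,\cP(\varphi,\varphi)=\int\zeta$.
\end{proof}

\subsection{Uniqueness for the quadratic equation}

We write $\Delta_z\chi(s)=\chi(s+z)+\chi(s-z)-2\chi(s)$. We need a weak Harnack inequality of a standard type, which we prove in Appendix \ref{app:harnack} because our jump measures may be singular.

\begin{lemma}\label{lem:harnack}
Let $\nu$ be a measure on $(0,\eps]$ that satisfies the bounds \eqref{scale} for $r\leq\eps$, and let $\cL\chi=\int\Delta_z\chi\,\nu(dz)$. There are $b,D>0$, depending only on $c_0,C_0,L_1$, with the following property. Let $\rho\geq0$ be a locally finite measure and $\beta\geq0$. Assume that
$$\int\cL\chi\,d\rho\leq\beta\int\chi\,d\rho\quad\text{for all }0\leq\chi\in C_c^2(x_0-D\eps,x_0+D\eps).$$
Then $\rho\geq c'\rho(I)\,dx$ on $I=(x_0-b\eps,x_0+b\eps)$, where $c'>0$ depends only on $c_0,C_0,L_1,\eps,\beta$.
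\end{lemma}

\begin{prop}\label{prop:liouville}
If $\varphi$ satisfies \eqref{scale} and $\cP(\varphi,\varphi)=\kappa$ almost everywhere, then $\varphi=\varphi_0$.
\end{prop}

\begin{proof}
Let $\alpha\geq0$ be the largest number such that $\varphi\geq\alpha\varphi_0$, and let $\rho=\varphi-\alpha\varphi_0\geq0$. By \eqref{kappa},
\begin{equation}\label{excess}
\cP(\rho,\rho)+2\alpha\,\cP(\varphi_0,\rho)=\kappa(1-\alpha^2)\quad\text{almost everywhere}.
\end{equation}
In particular $\alpha\leq1$.

\smallskip
\textit{Step 1: $\rho$ is a supersolution.} Fix $N>1$ and put $V=[1/(2N),2N]$ and $A=2\max_V\varphi_0$. Take $\eps<1/(8N)$ so small that $\varphi_0(\eps)\geq2A$. Let $\chi\geq0$ be a $C^2$ function supported in $V$. Integrating \eqref{excess} against $\chi''$ gives
$$B(\rho,\rho)+2\alpha B(\varphi_0,\rho)=0,$$
where
$$B(\varphi,\tilde\varphi)=\iint\big[\chi(s+z)+\chi(|s-z|)-2\chi(\max(s,z))\big]\,\varphi(dz)\,\tilde\varphi(ds).$$
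We discard the positive terms for the pairs with $\min(z,s)>\eps$. This gives
$$B(\rho,\rho)\geq2\iint_{z\leq\eps}\Delta_z\chi(s)\,\rho(dz)\,\rho(ds)-4\rho((\eps,2N])\int\chi\,d\rho .$$

Next write $B(\varphi_0,\rho)=\int\Theta\,d\rho$. For $s\leq\eps$, the convexity of $\varphi_0$ gives
$$\Theta(s)=\int\chi(x)\big[\varphi_0(x-s)+\varphi_0(x+s)-2\varphi_0(x)\big]dx\geq0 .$$
For $s>\eps$,
\begin{align*}
\Theta(s)={}&\int_0^\eps\Delta_z\chi(s)\,\varphi_0(z)\,dz-2\chi(s)\int_\eps^s\varphi_0\\
&+\int\chi(x)\big[\varphi_0(|x-s|)\one_{|x-s|>\eps}+\varphi_0(x+s)-2\varphi_0(x)\one_{x>s}\big]dx .
\end{align*}
The last bracket is non-negative for $x\leq s$, and also for $x>s+\eps$ by convexity. In between, it is at least $-A$ on the support of $\chi$. Moreover,
$$\int_0^\eps\Delta_z\chi(s)\,dz\geq\int_s^{s+\eps}\chi-2\eps\chi(s).$$
Hence, for all $s>0$,
$$\Theta(s)\geq\int_0^\eps\Delta_z\chi(s)\,(\varphi_0(z)-A)\,dz-C_{N,\eps}\,\chi(s).$$
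We have shown that $\int\cL\chi\,d\rho\leq\beta\int\chi\,d\rho$, where $\beta$ depends only on $N,\eps,C_0$ and
$$\nu=\big(\rho+\alpha(\varphi_0-A)\,dx\big)\big|_{(0,\eps]} .$$
On $(0,\eps]$ we have $\varphi/2\leq\nu\leq\varphi$. So Lemma \ref{lem:harnack} applies, with $b$ and $D$ independent of $\eps$.

\smallskip
\textit{Step 2: conclusion.} Choose $\eps$ so small that also $D\eps<1/(2N)$. We apply Lemma \ref{lem:harnack} along a chain of overlapping intervals and obtain
\begin{equation}\label{chain}
\rho\geq c_N\,\rho([1/N,N])\,dx\quad\text{on }[1/N,N],
\end{equation}
where $c_N>0$ depends only on $N$ and the constants in \eqref{scale}.

The dilation $\varphi\mapsto R^{1/2}\varphi(R\,\cdot)$ preserves the hypotheses and fixes $\varphi_0$. So \eqref{excess} and \eqref{chain} hold for every dilate $\rho_R$ of $\rho$. If $\inf_R\rho_R([1/N,N])$ were positive, then \eqref{chain} would bound $\rho$ from below by a positive multiple of $\varphi_0$ on all of $(0,\infty)$. This would contradict the choice of $\alpha$, so the infimum is zero.

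Now integrate \eqref{excess} for $\rho_R$ against a fixed $\zeta\geq0$ with $\int\zeta=1$. By \eqref{local},
$$\kappa(1-\alpha^2)\leq C_{\zeta,C_0}/N+C_{\zeta,C_0,N}\,\rho_R([1/N,N]).$$
Taking the infimum over $R$ and then letting $N\to\infty$ gives $\alpha=1$. By \eqref{excess}, $\cP(\varphi_0,\rho)=0$ almost everywhere, and therefore $\rho=0$.
\end{proof}

\subsection{The logarithmic law}

\begin{proof}[Proof of Theorem \ref{theo:spectra}(ii)]
By scaling we may assume $\Pi=1$. Lemma \ref{lem:blowdown} and Proposition \ref{prop:liouville}, applied to $\kappa^{1/2}\varphi$, show that $\gamma_R\to\kappa^{-1/2}dx/x$ as $R\to\infty$. In other words,
\begin{equation}\label{shell}
M(r)^{1/2}\,g((r,Lr])\longrightarrow\kappa^{-1/2}\log L\qquad(r\to\infty).
\end{equation}
Since $M(2r)\sim M(r)$, the case $L=2$ gives
$$M(2r)^{3/2}-M(r)^{3/2}\longrightarrow\tfrac32\kappa^{-1/2}\log2 .$$
Summing over dyadic scales yields $M(r)^{3/2}\sim\frac32\kappa^{-1/2}\log r$. Inserting this in \eqref{shell} proves the claim, with the constant $(2/(3\kappa))^{1/3}=C_*$.
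\end{proof}

\section{Existence of stationary states}\label{sec:exist}

Both constructions produce a fixed point of an explicit Euler step for a truncated equation. The truncations only remove mass and energy, so $P[g]\leq p$ and Lemma \ref{lem:lower} applies. The next lemma allows us to remove them.

\begin{lemma}\label{lem:compact}
Let $g_j\geq0$ be measures on $[0,\infty)$ for which $M(1)$ and $\sup_{r\geq1}\mu(r)$ are bounded uniformly in $j$. Then a subsequence converges against $C_c([0,\infty))$ to a measure $g$, and along it $P[g_j](r)\to P[g](r)$ for every $r>0$.
\end{lemma}

\begin{proof}
The product measures converge as well, and $K_r$ is continuous. By \eqref{tail}, the triples with $s>Nr$ contribute $O(1/N)$ uniformly in $j$.
\end{proof}

\subsection{General sources}

\begin{proof}[Proof of Theorem \ref{theo:exist}]
We first build states with a prescribed condensate $n\in(0,1)$, and then let $n\to0$.

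\smallskip
\textit{Step 1: a truncated problem.} Let $0<\delta<1/4$, and let $\mathcal K$ be the set of measures $\tilde g\geq0$ on $[\delta,1/\delta]$ with $\int x\,d\tilde g\leq\Pi/\delta$. This set is convex and weakly compact. For $\tilde g\in\mathcal K$ put $g=n\delta_0+\tilde g$, where $\delta_0$ is the Dirac mass at $0$.

Collecting the positive and the negative terms of \eqref{Kpsi} defines two finite measures $\Gamma^\pm\geq0$ on $(0,\infty)$ such that
$$\int\psi\,d(\Gamma^+-\Gamma^-)=\int K_\psi\,dg^{\otimes3}\quad\text{for continuous }\psi\text{ with }\psi(0)=0 .$$
The point $0$ is isolated in $\{0\}\cup[\delta,1/\delta]$, so the weights in \eqref{Kpsi} are continuous and bounded on this set. Hence $\int\psi\,d\Gamma^\pm$ depends continuously on $\tilde g$, and $\Gamma^-\leq C_{\delta,\Pi}\,\tilde g$.

Let $0\leq\omega\leq1$ be continuous, supported in $[\delta,1/\delta]$, and equal to $1$ on $[2\delta,1/(2\delta)]$. Set
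$$T\tilde g=\tilde g+\tau\big(\omega(\Gamma^++\sigma)-\Gamma^--\delta\tilde g\big).$$
For small $\tau>0$ this measure is non-negative. Since $K_\psi=0$ for $\psi(x)=x$,
$$\int x\,dT\tilde g\leq(1-\tau\delta)\int x\,d\tilde g+\tau\Pi\leq\Pi/\delta .$$
So $T$ maps $\mathcal K$ continuously into itself, and the Schauder-Tychonoff theorem gives a fixed point. At the fixed point,
$$\eta:=\Gamma^+-\Gamma^-+\sigma=\delta\tilde g+(1-\omega)(\Gamma^++\sigma)\geq0 .$$
Testing against $x$ and against $\min(r,x)$ gives
\begin{equation}\label{eta}
\int x\,d\eta=\Pi,\qquad 0\leq P[g](r)=p(r)-\int\min(r,x)\,d\eta .
\end{equation}

\smallskip
\textit{Step 2: the limit $\delta\to0$.} By \eqref{Mmu}, $\mu(r)^2\leq Cp(r)/n$. Hence $M(r)\leq n+C(Jr/n)^{1/2}$, and Lemma \ref{lem:compact} applies. Taking $r=2\delta$ in \eqref{eta} gives $\int_{(0,2\delta]}x\,d\eta\leq2J\delta$. So, for fixed $r$ and $N$ and small $\delta$,
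$$\int\min(r,x)\,d\eta\leq2J\delta+r\delta M(N)+r\Pi/N .$$
The left side therefore tends to $0$ with $\delta$. The limit is a stationary state with source $\sigma$ and $g(\{0\})=n$.

\smallskip
\textit{Step 3: the limit $n\to0$.} Let $g_n$ be such a state for the source $\sigma_n=\sigma+n\one_{(0,1)}dx$. It satisfies \eqref{charge}. Otherwise, a non-zero $\chi\geq0$ supported near $0$ would have $K_\chi\geq0$ almost everywhere and $\int\chi\,d\sigma_n>0$, contradicting \eqref{weak}. By Proposition \ref{prop:conc},
$$\mu(r)\leq C(\Pi+1)^{1/3},\qquad M(r)\leq n+C((J+1)r)^{1/3}$$
for $g_n$. Lemma \ref{lem:compact} now gives a limit that is a stationary state with source $\sigma$ and has no atom at $0$.
\end{proof}

\subsection{The gain and loss operators on non-increasing functions}

For $0<y<x$ define
\begin{gather*}
H(x,y)=\int_y^xf,\qquad U(x,y)=\int_y^xf(z)f(x+y-z)\,dz,\\
A(x,y)=\int_0^\infty f(y+t)f(x+t)\,dt .
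\end{gather*}
Up to a factor $\pi$, $H$ is the difference of two hyperplane integrals of $f$. We split \eqref{Q} according to which of $x,x_2,x_3,x_4$ is smallest, and call that energy $y$ in the last three cases. In the first case the terms containing $f(x)$ cancel. The result is $Q(f)(x)=F(x,f(x))$, where
\begin{equation}\label{F}
F(x,u)=\int_0^\infty\!\!\int_0^\infty f(x+t)f(x+t')f(x+t+t')\,dt\,dt'+\int_0^x\sqrt{\frac yx}\;Z(x,y,u)\,dy
\end{equation}
and
$$Z=(f(y)+u)\,U+2(f(y)-u)\,A-4u\,f(y)\,H .$$
Write $F(x,u)=G(x)-u\lambda(x)$. The gain $G$ and the loss rate $\lambda$ are controlled by the largest hyperplane integral $\pi\|f\|_{L^1}$:
\begin{equation}\label{gainloss}
0\leq G\leq\|f\|_{L^\infty}\|f\|_{L^1}^2,\qquad|\lambda|\leq6\|f\|_{L^1}^2 .
\end{equation}

\begin{lemma}\label{lem:monotone}
Let $f\geq0$ be bounded and non-increasing, with bounded support. If $6\tau\|f\|_{L^1}^2<1$, then $f+\tau Q(f)$ is non-negative and non-increasing.
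\end{lemma}

\begin{proof}
Non-negativity follows from \eqref{gainloss}. By approximation we may assume that $f$ is smooth. Since
$$(f+\tau Q(f))'=(1-\tau\lambda)f'+\tau\,(\partial_xF)(x,f(x)),$$
it suffices to show that $\partial_xF(x,u)\leq0$ at $u=f(x)$. The first term of \eqref{F} is non-increasing in $x$. Also $Z(x,x,f(x))=0$. It is therefore enough to prove that $\mathcal DZ\leq0$, where $\mathcal D=\partial_x-1/(2x)$ acts with $u$ and $y$ fixed.

Put $e=f-u$, which is non-negative on $(0,x)$ and vanishes at $x$. Let $\tilde H$ and $\tilde U$ be $H$ and $U$ with $f$ replaced by $e$. Expanding,
$$Z=-\big(2u+3e(y)\big)u^2\,(x-y)+\big(2u+e(y)\big)\tilde U+2e(y)\,(A-u\tilde H).$$
We treat the three terms in turn. First, $\mathcal D(x-y)\geq1/2$. Second, $\tilde U\geq0$ and
$$\partial_x\tilde U=\int_y^xe(z)f'(x+y-z)\,dz\leq0,$$
so $\mathcal D\tilde U\leq0$. For the third, let $dw=-f'(x+t)\,dt$ on $(0,\infty)$, a non-negative measure of mass $u$. Then
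$$A=\int\Big(\int_y^{y+t}f\Big)dw(t),\qquad\partial_x(A-u\tilde H)=-\int f(y+t)\,dw(t).$$
Since $f$ is non-increasing,
$$u\tilde H-A\leq\int\Big(\int_y^xf-\int_y^{y+t}f\Big)dw(t)\leq x\int f(y+t)\,dw(t).$$
Hence $\mathcal D(A-u\tilde H)\leq0$, and the proof is complete.
\end{proof}

\subsection{Non-increasing sources}

\begin{proof}[Proof of Theorem \ref{theo:pointwise}]
For $R>1$, let $\mathcal K$ be the set of non-increasing functions $0\leq f\leq R$ that vanish on $(R,\infty)$. It is convex and compact in $L^1$. For small $\tau$, Lemma \ref{lem:monotone} shows that
$$Tf=\one_{(0,R]}\min\big\{R,\ f+\tau(Q(f)+S)\big\}$$
maps $\mathcal K$ into itself. This map is continuous in $L^1$ by \eqref{F}. Let $f_R$ be a fixed point, and $g_R=\sqrt x\,f_R\,dx$.

On $(0,R)$, the function $Q(f_R)+S$ vanishes where $f_R<R$ and is non-negative where $f_R=R$. On $(R,\infty)$ it equals $G+S\geq0$. By Lemma \ref{lem:weak}, the measure $\eta=\sqrt x\,(Q(f_R)+S)\,dx\geq0$ has mass $J$ and satisfies \eqref{eta}. In particular $P[g_R]\leq p$.

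By monotonicity, $M(x/4)$ and $\mu(x)$ are both at least $c\,x^{3/2}f_R(x)$. So \eqref{Mmu} gives
\begin{equation}\label{ptw}
f_R(x)\leq C\,p(x)^{1/3}x^{-3/2}\leq C\min\big\{J^{1/3}x^{-7/6},\ \Pi^{1/3}x^{-3/2}\big\}.
\end{equation}
Hence $\{f_R=R\}\subset(0,\delta_R]$ for some $\delta_R\to0$, and
$$\int\min(r,x)\,d\eta\leq J\delta_R+r\Pi/R\longrightarrow0 .$$
By Helly's theorem and Lemma \ref{lem:compact}, a subsequence of $f_R$ converges pointwise to a non-increasing function $f$. This function satisfies \eqref{ptw}, and $\sqrt x\,f\,dx$ is a stationary state without condensate.

For fixed $x$, the bound \eqref{ptw} gives $H+U+A\leq C_{x,J,\Pi}\,y^{-1/6}$. Every term of the second integrand in \eqref{F} is thus dominated by a multiple of $y^{-5/6}$. The terms for which $x$ is the smallest energy are integrable because $f$ is bounded and integrable on $(x,\infty)$. So the collision integral converges absolutely, and dominated convergence gives $Q(f)+S=0$ almost everywhere.

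Finally, for every $L>1$ monotonicity gives
$$\frac{g((x,Lx])}{\frac23(L^{3/2}-1)}\leq x^{3/2}f(x)\leq\frac{g((x/L,x])}{\frac23(1-L^{-3/2})}.$$
Taking $L=L_0$ and using Theorem \ref{theo:spectra}(i) gives the bounds near $0$. Using Theorem \ref{theo:spectra}(ii) and then letting $L\to1$ gives the limit at infinity. That limit is positive, so $f>0$ everywhere.
\end{proof}

\appendix
\section{Two computations}

\subsection{Proof of \eqref{kappa}}\label{app:const}

By homogeneity we may take $r=1$. Let $s>1/2$ be the larger variable and $d=|s-1|$. Then
$$\int_d^s(z-d)z^{-3/2}dz=2(\sqrt s-\sqrt d)^2/\sqrt s .$$
We substitute $t=\sqrt{d/s}$ separately on $s<1$ and on $s>1$, and obtain
\begin{align*}
\cP(\varphi_0,\varphi_0)&=4\int_{1/2}^\infty\big(1-\sqrt{d/s}\big)^2\,\frac{ds}s
=4\int_0^1\Big(\frac{2t(1-t)^2}{1+t^2}+\frac{2t(1-t)}{1+t}\Big)dt\\
&=4\big[(\pi-3)+(3-4\log2)\big].
\end{align*}

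\subsection{Proof of Lemma \ref{lem:harnack}}\label{app:harnack}

After a translation, a dilation and a multiplication of $\nu$ by $\eps^{1/2}$, we may assume $x_0=0$ and $\eps=1$. In this proof, constants depend on $c_0,C_0,L_1$. By \eqref{scale}, the symbol $\Phi(k)=2\int(1-\cos kz)\,\nu(dz)$ satisfies
$$c\min\{k^2,|k|^{1/2}\}\leq\Phi(k)\leq Ck^2 .$$
So the convolution semigroup generated by $\cL$ has smooth even probability densities $q_t$, with Fourier transforms $e^{-t\Phi}$. We have $q_1(0)\geq c$ and $|q_1'|\leq C$. Hence there are $\eta_0>0$ and $0<b\leq 1/2$ such that $q_1\geq3\eta_0$ on $[-2b,2b]$.

We bound $q_t$ away from the origin by exponential tilting. For $a>0$,
$$\operatorname{Re}\Phi(k\pm ia)\geq\Phi(k)-2\int(\cosh az-1)\,\nu(dz)\geq\Phi(k)-Ce^a .$$
Fourier inversion gives $q_t(x)\leq Ct^{-2}\exp(Cte^a-a|x|)$ for $0<t\leq1$. Choosing $a=\log(e/t)$, we find $q_t(x)\leq Ce^{-|x|}$ for $|x|\geq2$. So we can fix $D$ such that $q_t(x)\leq\eta_0$ whenever $|x|\geq D-2$ and $0<t\leq1$.

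Let $0\leq\zeta\in C_c^\infty(-b,b)$ with $\int\zeta=1$. Let $\Psi$ be smooth and convex, with $(u-2\eta_0)_+\leq\Psi(u)\leq(u-\eta_0)_+$. For $0\leq t\leq1$, the function $\chi_t=\Psi(q_t*\zeta)$ is supported in $[-D+1,D-1]$. By convexity, $\partial_t\chi_t\leq\cL\chi_t$. The hypothesis therefore gives
$$\frac d{dt}\int\chi_t\,d\rho\leq\beta\int\chi_t\,d\rho .$$
Since $\chi_1\geq\eta_0$ on $(-b,b)$ and $\chi_0\leq\zeta$, we conclude that
$$\eta_0\,\rho((-b,b))\leq e^\beta\int\zeta\,d\rho .$$
As $\zeta$ is arbitrary, this proves the lemma. \qed

\end{document}
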